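\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\mathbf P}
\newcommand{\Q}{\mathbf Q}
\newcommand{\E}{\mathbf E}
\newcommand{\EE}{\mathscr E}
\newcommand{\DD}{\mathscr D}
\newcommand{\F}{\mathcal F}
\newcommand{\LL}{\mathcal L}
\newcommand{\RR}{\mathcal R}
\newcommand{\Var}{\mathbf{Var}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\vv}{\varepsilon}
\def\<{\langle}\def\>{\rangle}
\title{\bf The Poincar\'e Inequality On Loop Spaces Over Manifolds Of Nonpositive Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Ornstein--Uhlenbeck Dirichlet form for the Brownian bridge of duration $T$ on a Cartan--Hadamard manifold of bounded geometry. It has a spectral gap for all $T$ below a threshold which does not depend on the end points. It has a gap for every $T$ if the curvature is bounded above by a negative constant, or if the manifold is a symmetric space. In general the threshold cannot be removed: we construct a three dimensional example whose loop space has a gap for small $T$ and none for large $T$, although the energy has only one critical point.
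\end{abstract}

\section{Introduction}

{\bf A.} Let $M$ be a Cartan--Hadamard manifold of dimension $n\geq2$, that is, a complete simply connected manifold of nonpositive sectional curvature. We assume that $M$ has \emph{bounded geometry}: the curvature tensor and each of its covariant derivatives are bounded. The universal cover of any closed manifold of nonpositive curvature is an example. For $a,b\in M$ and $T>0$ put
$$\Omega_{a,b}=\{\omega\in C([0,T];M):\ \omega_0=a,\ \omega_T=b\}.$$
Let $p_t$ be the heat kernel of $\frac12\Delta$, let $\p_a$ be the law of Brownian motion started at $a$, and let $(\F_t)$ be the natural filtration. The pinned Wiener measure $\p=\p^T_{a,b}$ on $\Omega_{a,b}$ is determined by
$$\frac{d\p}{d\p_a}\Big|_{\F_t}=\frac{p_{T-t}(\omega_t,b)}{p_T(a,b)},\qquad t<T.$$
Its expectation is denoted by $\E$.

\medskip
{\bf B.} Identify $T_aM$ with $\R^n$ and let $/\!/_t$ be stochastic parallel translation. Let $H_0$ be the space of paths $h:[0,T]\to\R^n$ with $h_0=h_T=0$ and $|h|^2_{H_0}=\int_0^T|\dot h|^2dt<\infty$. A cylinder function is $F=\mathsf f(\omega_{t_1},\dots,\omega_{t_k})$, where $0<t_i<T$ and $\mathsf f$ is smooth and bounded with bounded gradient. Its gradient $DF\in H_0$ and its energy are given by
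$$\<DF,h\>_{H_0}=\sum_i\<\nabla_i\mathsf f,/\!/_{t_i}h_{t_i}\>,\qquad \EE(F)=\E|DF|_{H_0}^2 .$$
The closure $(\EE,\DD)$ is the O-U Dirichlet form. Rescaling time to $[0,1]$ only multiplies it by $1/T$. The spectral gap is
$$\lambda(a,b,T)=\inf\{\EE(F)/\Var(F):\ F\in\DD\text{ not constant}\},$$
and the Poincar\'e inequality is the statement $\lambda(a,b,T)>0$. On $\R^n$ one has $\lambda=1$. Our result is the following.

\medskip\noindent
{\bf Theorem \ref{main}.} {\it Let $M$ be a Cartan--Hadamard manifold of bounded geometry.
\begin{enumerate}
\item[(i)] There is $T_0>0$ such that $\lambda(a,b,T)>0$ for all $a,b\in M$ and $T\leq T_0$. Moreover $\lambda(a,b,T)\to1$ as $T\to0$.
\item[(ii)] If the sectional curvature is bounded above by a negative constant, or if $M$ is a symmetric space, then $\lambda(a,b,T)>0$ for all $a,b\in M$ and all $T>0$.
\item[(iii)] There are such a manifold of dimension three, a point $o$ in it and $T_1<\infty$ with $\lambda(o,o,T)=0$ for every $T\geq T_1$.
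\end{enumerate}}

In particular the Poincar\'e inequality holds on each connected component of the based loop space of every closed manifold of negative curvature (Corollary \ref{closed}).

\medskip
{\bf C. Historical Remark.}
On the unpinned path space the Poincar\'e inequality is due to Fang \cite{Fa}, and the logarithmic Sobolev inequality holds as well \cite{Hs,CHL}. Pinning the end point changes the problem. Gross \cite{Gr} obtained a logarithmic Sobolev inequality on loop groups with an added potential. Eberle \cite{Eb1} found a simply connected closed manifold whose loop space has no gap, the obstruction being loops which wind many times around a stable closed geodesic. He also proved local inequalities \cite{Eb2}. Building on these, Chen, Li and Wu \cite{CLW2} obtained a weak Poincar\'e inequality with an explicit rate under positive Ricci curvature.

In nonpositive curvature the energy on $\Omega_{a,b}$ has a single, nondegenerate critical point, so Eberle's obstruction is absent and one expects a gap. Chen, Li and Wu \cite{CLW1} proved this for hyperbolic space, starting from Aida's weighted logarithmic Sobolev inequality \cite{Ai2}. Aida \cite{Ai3} extended the result to a class of rotationally symmetric manifolds, with paths ending at the pole, and found the limit of the gap as $T\to0$. As he explains there, an earlier result of his for manifolds with a pole needs strong assumptions which exclude hyperbolic space. These arguments rest on global control of $\Hess\log p_t$. To our knowledge the question has remained open for general pinched negative curvature, and for general Cartan--Hadamard manifolds at any value of $T$.

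Parts (i) and (ii) confirm the expectation, and their proofs use no derivative estimate on the heat kernel. We work with the F\"ollmer drift \cite{Fo} of the measure $F^2\p$. Integration by parts shows that it satisfies a stochastic geodesic equation, up to an error controlled by $\EE(F)$. Convexity of the distance then forces $\EE(F)$ to be large when $F$ lives on paths which travel far. The use of this drift for functional inequalities follows \cite{CHL,Le}, and stochastic Euler--Lagrange equations of this kind are studied in \cite{LC}. Proposition \ref{drift} is a dual form of the Clark--Ocone estimates in \cite{Ai2,Ai3}. That uniform integrability together with irreducibility gives a gap goes back to \cite{Ai1}; see also \cite{Wa}.

Part (iii) shows that the expectation is false in general, and that the existence of a gap can depend on $T$. The heuristic reason is as follows. A path moving at speed $v$ along a flat plane with normal curvature $-k(x)$ oscillates about the plane, with zero-point energy $\frac12v\sqrt{k(x)}$. A circular loop of duration $T$ is pulled towards its centre with force $2\pi v/T$. Both are of order $v$, so for large $T$ a shallow groove in $k$ can hold the loop in place. Confinement by zero-point energy is known for Schr\"odinger operators \cite{Si}. Our example has no compact quotient built in, and we do not know whether (iii) can occur on the cover of a closed manifold.

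Section 2 collects the known results that we need. Section 3 estimates the drift and reduces the Poincar\'e inequality to a bound on far travelling paths, which is proved in Section 4. Section 5 constructs the example, and Section 6 completes the proof.

\section{Notation and known results}

We write
$$\tau=T-t,\qquad r=d(b,\cdot),\qquad f=\tfrac12r^2,\qquad \rho=\sup_{t\le T}r(\omega_t),\qquad B_R=\{r\leq R\}.$$
Tensors are evaluated at $\omega_t$ and read in the frame $/\!/_t$. The anti-development of $\omega$ is $w$. We fix a smooth function $\chi:\R\to[0,1]$ equal to $1$ on $(-\infty,\frac12]$ and to $0$ on $[1,\infty)$. A constant is \emph{geometric} if it depends only on $n$ and on the bounds for the curvature and its derivatives.

The first lemma consists of the Hessian comparison theorem and the heat kernel comparison theorems \cite{DGM,CY}, combined with the bounds of \cite{DM} on hyperbolic space.

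\begin{lem}\label{comp}
There is a geometric constant $C$ such that $I\leq\Hess f\leq C(1+r)I$. With $d=d(x,y)$ and $g_t(x,y)=(2\pi t)^{-n/2}e^{-d^2/2t}$, and some $c_T>0$,
$$c_T\,e^{-Cd}g_t(x,y)\leq p_t(x,y)\leq g_t(x,y),\qquad 0<t\leq T.$$
\end{lem}

Call an adapted process $h$ \emph{admissible} if $h_0=0$, $\dot h$ is bounded, and $h=0$ on $[T',T]$ for some deterministic $T'<T$.

\begin{lem}[\cite{Dr}]\label{ibp}
For $F\in\DD$ and admissible $h$,
$$\E\<DF,h\>_{H_0}=\E\Big[F\int_0^T\<\dot h+\tfrac12\Ric h,dw\>\Big].$$
\end{lem}

Under $\p_a$ this is Driver's formula. It is the dual form of the Clark--Ocone formula and holds whenever $\Ric$ is bounded \cite{Hs,CHL,Ai3}. To pass to $\p$, apply it to $Fp_{T-t}(\omega_t,b)$ with $F$ cylindrical and $t$ close to $T$. The last factor is not differentiated, since $h_t=0$. Closability follows in the usual way, and the formula extends to $\DD$.

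We use the chain rule for $D$ and three standard facts.
\begin{itemize}
\item If $\pi(t,x)$ is bounded, continuous and $L$-Lipschitz in $x$, and $I$ is an interval, then $\Pi=\sup_{t\in I}\pi(t,\omega_t)\in\DD$ and $|D\Pi|_{H_0}\leq L\sqrt T$. This is clear for maxima over finite sets and passes to the limit by weak compactness. It applies to truncations of $\rho$.
\item If $\chi_j\in\DD$ have bounded gradients and $\sum\chi_j^2=1$, then
\begin{equation}\label{ims}
\sum_j\EE(\chi_jF)=\EE(F)+\E\Big[F^2\sum_j|D\chi_j|_{H_0}^2\Big].
\end{equation}
\item Time reversal carries $\p^T_{a,b}$ and its Dirichlet form to $\p^T_{b,a}$ and its Dirichlet form.
\end{itemize}

Let $H_t(\cdot|\cdot)$ denote relative entropy on $\F_t$.

\begin{lem}[\cite{Fo,Le}]\label{foll}
Let $\nu$ be a probability measure with bounded density with respect to $\p$. There is an adapted process $\beta$, the \emph{drift} of $\nu$, such that $B=w-\int_0^\cdot\beta\,dt$ is a $\nu$-Brownian motion on $[0,T)$ and
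$$\tfrac12\E_\nu\int_0^t|\beta|^2ds=H_t(\nu|\p_a)<\infty,\qquad t<T.$$
\end{lem}

The last result is needed only for the limit in part (i). For $d(a,b)<l\leq\infty$ let
$$\lambda^l(T)=\sup_{G\in L^2(\p)}\inf\big\{\EE(F):\ F\in\DD,\ F=0\text{ on }\{\rho\geq l\},\ \E F^2=1,\ \E FG=0\big\}.$$
By the min-max principle $\lambda^\infty(T)=\lambda(a,b,T)$.

\begin{lem}[\cite{Ai3}]\label{aida}
For $l<\infty$, $\lambda^l(T)\to1$ as $T\to0$.
\end{lem}

This is the first main theorem of \cite{Ai3}. Its hypotheses are a Gaussian upper bound on $p_t$, bounded Ricci curvature, closability, absence of cut points of $b$ in $B_l$, and $\inf_{B_l}\Hess f>\frac12$. All of them hold here. The limit found there is the bottom of the spectrum of the index form of the geodesic from $a$ to $b$, relative to $|h|^2_{H_0}$. It equals $1$ because the curvature term is nonnegative and vanishes on tangential fields.

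\section{Some estimates on the drift of a perturbed bridge}

In this section $\nu$ is a probability measure with bounded density with respect to $\p$, carried by $\{\rho\leq R\}$ for some $R\geq1$. Its drift is $\beta$, and $\|\xi\|^2=\E_\nu\int_0^T|\xi_t|^2dt$. Constants may depend on $M,a,b,T$. They depend on $R$ only when written $C_R$.

Let $\theta$ be the Jacobian of $\exp_b$, regarded as a smooth function on $M$, so that $\<\nabla f,\nabla\log\theta\>=\Delta f-n$. Let $\psi$ be either $0$ or $\frac12\log\theta$, and put
$$\Phi_t=\frac f\tau+\frac n2\log(2\pi\tau)+\psi,\qquad u=\beta+\nabla\Phi,\qquad W=\partial_t\Phi+\tfrac12\Delta\Phi-\tfrac12|\nabla\Phi|^2 .$$
For the second choice, $-\nabla\Phi$ is the drift of the semi-classical bridge of Elworthy and Truman \cite{ET}. Direct computation gives
\begin{equation}\label{W}
W=W^0:=\frac{\Delta f-n}{2\tau}\geq0\ \ \text{ if }\psi=0,\qquad
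W=\tfrac12\Delta\psi-\tfrac12|\nabla\psi|^2\ \ \text{ if }\psi=\tfrac12\log\theta .
\end{equation}
By It\^o's formula the exponential local martingale of $-\int\<\nabla\Phi,dw\>$ is
$$\ell_t=\exp\Big(\Phi_0(a)-\Phi_t(\omega_t)+\int_0^tW\,ds\Big).$$
In particular $\ell_t\p_a$ has mass at most one on $\F_t$.

\begin{lem}\label{ent}
\begin{enumerate}
\item[(a)] $\frac12\E_\nu\int_0^t|u|^2ds=H_t(\nu|\ell_t\p_a)$, and $\|u\|<\infty$.
\item[(b)] If $\psi=\frac12\log\theta$, then $H_T(\nu|\p)\leq\frac12\|u\|^2+C_R$.
\item[(c)] The variable $\Lambda=\int_0^TW^0dt$ satisfies $\E e^\Lambda<\infty$. For each $R$ there is $\Lambda_R\in\DD$ with $|D\Lambda_R|_{H_0}\leq C_R$ such that, on $\{\rho\leq R\}$, $\Lambda_R=\Lambda$ and $\<D\Lambda_R,h\>_{H_0}=\int_0^T\<\nabla W^0,h\>dt$ for admissible $h$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $\E_\nu\log\ell_t=-\E_\nu\int_0^t(\<\nabla\Phi,\beta\>+\frac12|\nabla\Phi|^2)ds$. With Lemma \ref{foll} this gives the identity in (a). Also
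$$H_t(\nu|\ell_t\p_a)=H_t(\nu|\p)+\E_\nu\Big[\log\frac{p_\tau(\omega_t,b)e^{\Phi_t(\omega_t)}}{p_T(a,b)e^{\Phi_0(a)}}-\int_0^tW\,ds\Big].$$
By Lemma \ref{comp} the logarithm is bounded by $C_R$ in absolute value. By (\ref{W}), $W$ is bounded below on $B_R$, and it is bounded there for the second choice of $\psi$. Letting $t\uparrow T$ proves (a) and (b).

For (c) take $\psi=0$. Since $p_\tau\leq g_\tau$,
$$\E\exp\int_0^tW^0ds\leq\frac{g_T(a,b)}{p_T(a,b)}\int\ell_t\,d\p_a\leq\frac{g_T(a,b)}{p_T(a,b)},$$
so $\E e^\Lambda<\infty$. Put $\Lambda_R=\int_0^T\chi(r/2R)W^0dt$. The gradient of the integrand is at most $C_R/\tau$, and $|h_t|\leq\sqrt\tau|h|_{H_0}$. Hence the integrals over $[0,t]$, $t<T$, belong to $\DD$ and have gradients bounded by $C_R$. They converge to $\Lambda_R$ in $L^2$, and (c) follows.
\end{proof}

The next lemma is the stochastic geodesic equation.

\begin{lem}\label{motion}
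Let $F\in\DD$ be bounded and vanish on $\{\rho>R\}$. Suppose that either
\begin{enumerate}
\item[(a)] $\nu=F^2\p$, in which case put $\zeta=0$ and $\mathcal I=\EE(F)$; or
\item[(b)] $\nu=F^2e^\Lambda\p$ and $F$ vanishes on $\{\Lambda>L\}$ for some $L$, in which case put $\zeta=\nabla W^0$ and $\mathcal I=\E[|DF|_{H_0}^2e^\Lambda]$.
\end{enumerate}
Then $\beta=m+\xi$, where $m$ and $\xi$ are adapted, $\|\xi\|^2\leq4\mathcal I$, and
\begin{equation}\label{geo}
dm=(\tfrac12\Ric\beta-\zeta)\,dt+dN
\end{equation}
for a $\nu$-martingale $N$ on $[0,T)$ with square integrable values.
\end{lem}

\begin{proof}
Let $\xi$ be the optional projection under $\nu$ of $2F^{-1}\frac d{dt}(DF)_t$. Then $\|\xi\|^2\leq4\mathcal I$. The density of $\nu$ belongs to $\DD$; in case (b) it equals $F^2e^{\Lambda_R\wedge(L+1)}$. Applying Lemma \ref{ibp} to this density gives
$$\E_\nu\int_0^T\big(\<\dot h,\xi\>+\<h,\zeta\>\big)dt=\E_\nu\int_0^T\<\dot h+\tfrac12\Ric h,\beta\>dt$$
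for admissible $h$. Thus $X_t=\beta_t-\xi_t-\int_0^t(\frac12\Ric\beta-\zeta)ds$ satisfies $\E_\nu\int\<\dot h,X\>dt=0$.

Let $s<t$ be Lebesgue points of $X$ as a function with values in $L^2(\nu)$. Take $\dot h=V(1_{[s,s+\epsilon]}-1_{[t,t+\epsilon]})/\epsilon$ with $V$ bounded and $\F_s$-measurable, and let $\epsilon\to0$. We obtain $\E_\nu[X_t|\F_s]=X_s$. So $X$ agrees at almost every time with a right continuous martingale $N$. It remains to modify $\xi$ on a null set of times.
\end{proof}

\begin{prp}\label{drift}
In the setting of Lemma \ref{motion},
$$\|u\|^2\leq C_*\big(R\,\mathcal I+\|\tau(\nabla W-\zeta)\|^2\big),$$
where $C_*$ depends only on $M$, $T$ and an upper bound for $|\Hess\psi|$ on $B_R$. Moreover $\tau^2\E_\nu|m_t|^2\to0$ along a sequence $t\uparrow T$.
\end{prp}

\begin{proof}
Put $q=m+\nabla\Phi=u-\xi$. By It\^o's formula and the identity $\Delta\nabla\Phi=\nabla\Delta\Phi+\Ric\nabla\Phi$, the drift of the process $\nabla\Phi_t(\omega_t)$ is
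$$\nabla W+(\Hess\Phi)u+\tfrac12\Ric\nabla\Phi .$$
Adding (\ref{geo}), we see that $q$ has drift
$$\Big(\frac{\Hess f}\tau+K\Big)(q+\xi)+\nabla W-\zeta,\qquad K=\Hess\psi+\tfrac12\Ric .$$
Let $|K|\leq\kappa$ on $B_R$. Since $I\leq\Hess f\leq CR$ there,
\begin{align*}
2\Hess f(q,q+\xi)&\geq\tfrac32\Hess f(q,q)-2\Hess f(\xi,\xi)\geq\tfrac32|q|^2-CR|\xi|^2,\\
2\tau\<q,K(q+\xi)\>&\geq-3\kappa\tau|q|^2-\kappa T|\xi|^2,\\
2\tau\<q,\nabla W-\zeta\>&\geq-\tfrac14|q|^2-4\tau^2|\nabla W-\zeta|^2 .
\end{align*}
Apply It\^o's formula to $e^{3\kappa t}\tau|q|^2$ and drop the quadratic variation and the initial value. This gives
$$e^{3\kappa t}\tau\E_\nu|q_t|^2\geq\E_\nu\int_0^te^{3\kappa s}\Big(\tfrac14|q|^2-(CR+\kappa T)|\xi|^2-4(T-s)^2|\nabla W-\zeta|^2\Big)ds .$$
By Lemma \ref{ent}(a), $\|q\|<\infty$. So the left side tends to zero along a sequence $t\uparrow T$, and the estimate follows. Finally $\tau m=\tau q-\nabla f-\tau\nabla\psi$, and $r(\omega_t)\to0$ boundedly. This proves the last assertion.
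\end{proof}

\begin{prp}\label{crit}
Suppose that for some $C_1$ and all bounded $F\in\DD$,
\begin{equation}\label{lyap}
\E[\rho F^2]\leq C_1\big(\EE(F)+\E F^2\big).
\end{equation}
Then $\lambda(a,b,T)>0$.
\end{prp}

\begin{proof}
Step (a). We show that the squares of the bounded $F\in\DD$ with $\EE(F)+\E F^2\leq2$ are uniformly integrable. Let $F_R=F\chi(\rho/R)$, so that $\EE(F_R)\leq C$. Take $\psi=\frac12\log\theta$, for which $\Hess\psi$ and $\nabla W$ are bounded on $B_R$. Lemma \ref{ent}(b) and Proposition \ref{drift}, applied to the normalisation of $F_R^2\p$, give
$$\E\Big[F_R^2\log\frac{F_R^2}{\E F_R^2}\Big]\leq C_R\big(\EE(F_R)+\E F_R^2\big)\leq C_R .$$
So the $F_R^2$ are uniformly integrable for each $R$. By (\ref{lyap}), $\E[F^2-F_R^2]\leq4C_1/R$. This proves the claim.

Step (b). Suppose that $\lambda(a,b,T)=0$. Subtracting medians and taking positive or negative parts, we find bounded $F_k\geq0$ with
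$$\E F_k^2=1,\qquad\p(F_k>0)\leq\tfrac12,\qquad\EE(F_k)\to0.$$
Since $\E[F_k^2;F_k\geq\frac12]\geq\frac34$, Step (a) gives $\delta\in(0,\frac12)$ with $\p(F_k\geq\frac12)\geq\delta$ for large $k$. The functions
$$G_k'=(1-4F_k)^+,\qquad G_k''=(4F_k-1)^+\wedge1$$
have product zero and energies tending to zero. Each equals $1$ with probability at least $\delta$.

Now take $\psi=0$. For $G=G'_k$ or $G_k''$ let $\nu$ be the normalisation of
$$\big(G\,\chi(\rho/R)\,\chi(\Lambda_R/L)\big)^2e^\Lambda\,\p .$$
Since $0\leq\Lambda<\infty$, the total mass before normalisation is at least $\delta/2$ when $R$ and $L$ are large. We are in case (b) of Lemma \ref{motion}, where $\zeta=\nabla W$. Proposition \ref{drift} and Lemma \ref{ent}(c) give
$$\|u\|^2\leq\frac{CR}\delta\Big(e^L\EE(G)+\frac1{R^2}+\frac{C_R}{L^2}\Big).$$
Choose $R$, then $L$, then $k$ large. We obtain mutually singular measures $\nu',\nu''$ with $\|u'\|^2,\|u''\|^2\leq1$.

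Let $\bar\nu=\frac12(\nu'+\nu'')$. By Lemma \ref{ent}(a), for $t<T$,
$$1\geq H_t(\nu'|\ell_t\p_a)+H_t(\nu''|\ell_t\p_a)=H_t(\nu'|\bar\nu)+H_t(\nu''|\bar\nu)+2H_t(\bar\nu|\ell_t\p_a).$$
The last term is nonnegative. The two before it tend to $\log2$ as $t\uparrow T$. Since $2\log2>1$, this is a contradiction.
\end{proof}

\section{An estimate over paths which travel far}

\begin{prp}\label{far}
There is a geometric constant $T_0\in(0,1]$ such that (\ref{lyap}) holds for all $a,b$ and $T\leq T_0$, with $C_1$ independent of $T$. Under either hypothesis of Theorem \ref{main}(ii), (\ref{lyap}) holds for all $a,b,T$.
\end{prp}

The proof uses two geometric lemmas, which are proved at the end of the section.

\begin{proof}
Step (a). It suffices to find $c>0$ and $R_0\geq1$ such that, for $R\geq R_0$ and bounded $F\in\DD$,
\begin{equation}\label{shell}
\EE(F)\geq cR\,\E F^2\qquad\text{if $F$ vanishes outside }\{R/4\leq\rho\leq R\}.
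\end{equation}
Indeed, choose smooth $\chi_j$ with $\sum_{j\geq0}\chi_j^2=1$ and $\sum(\chi_j')^2\leq C$, where $\chi_0$ is supported in $(-\infty,R_0]$ and $\chi_j$ in $[2^{j-2}R_0,2^jR_0]$ for $j\ge1$. Then (\ref{shell}) and (\ref{ims}) give
$$\E[\rho F^2]\leq R_0\E F^2+c^{-1}\sum_{j\geq1}\EE(\chi_j(\rho)F)\leq c^{-1}\EE(F)+(R_0+c^{-1}CT)\E F^2 .$$

Below we normalise $\E F^2=1$, put $\nu=F^2\p$, and use Lemma \ref{motion}(a). The function $\hat r=\sqrt{1+r^2}$ has $|\nabla\hat r|\leq1$ and $\Delta\hat r\leq C$. So It\^o's formula and Doob's inequality give
\begin{equation}\label{size}
\E_\nu\sup_{s\leq t}r(\omega_s)\leq1+d(a,b)+Ct+2\sqrt t+\E_\nu\int_0^t\<\beta,\nabla\hat r\>^+ds .
\end{equation}

Step (b). Assume one of the hypotheses of (ii), and take $\psi$ from Lemma \ref{phase}. Proposition \ref{drift} gives $\|u\|^2\leq C(R\,\EE(F)+1)$, with $C$ independent of $R$. Since $\<\nabla f,\nabla\hat r\>\geq0$, we have $\<\beta,\nabla\hat r\>\leq|u|+|\nabla\psi|$. Hence (\ref{size}) gives $R/4\leq C+\sqrt T\|u\|$. Together these imply (\ref{shell}) for large $R$.

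Step (c). Now let $M$ be general and $T\leq1$. From here on all constants are geometric. Let $F$ vanish on $\{\rho>R\}$, and put $d_0=1+d(a,b)$. We claim that for small $T$,
\begin{equation}\label{virial}
\E_\nu\int_0^T\tau|\beta|^2dt\leq C\big(R\,\EE(F)+TR^2+d_0^2\big).
\end{equation}
With $\phi$ from Lemma \ref{smooth}, consider
$$\Psi_t=\phi+\tau\<m,\nabla\phi\>+\frac{\tau^2}{32}|m|^2-\frac\tau2\Delta\phi .$$
The process $\nabla\phi(\omega_t)$ has drift $(\Hess\phi)\beta+\frac12\nabla\Delta\phi+\frac12\Ric\nabla\phi$ and martingale part $\int\Hess\phi\,dB$. By (\ref{geo}), $d\Psi$ is the sum of a martingale increment, the bracket terms
$$\frac{\tau^2}{32}d[N]+\tau\,d\Big[N,\int\Hess\phi\,dB\Big]\geq-8|\Hess\phi|^2_{HS}\,dt\geq-CR^2dt,$$
and $dt$ times
\begin{align*}
&\tau\Hess\phi(m,m+\xi)-\frac\tau{16}|m|^2+\Delta\phi+\<\xi,\nabla\phi\>-\frac\tau2\<\xi,\nabla\Delta\phi\>-\frac\tau4\Delta^2\phi\\
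&\qquad+\frac\tau2\Ric(2m+\xi,\nabla\phi)+\frac{\tau^2}{32}\Ric(m,m+\xi).
\end{align*}
The purpose of the term $-\frac\tau2\Delta\phi$ in $\Psi$ is to cancel $\frac\tau2\<m,\nabla\Delta\phi\>$. By Lemma \ref{smooth},
\begin{gather*}
\Hess\phi(m,m+\xi)\geq\tfrac12\Hess\phi(m,m)-\tfrac12\Hess\phi(\xi,\xi)\geq\tfrac14|m|^2-CR|\xi|^2,\\
|\<\xi,\nabla\phi\>|+|\<\xi,\nabla\Delta\phi\>|+|\Delta\phi|+|\Delta^2\phi|\leq R|\xi|^2+CR^2 .
\end{gather*}
For small $T$ the two Ricci terms are at least $-\frac\tau{16}|m|^2-C|\xi|^2-CR^2$. Therefore
$$\E_\nu\Psi_t-\E_\nu\Psi_0\geq\E_\nu\int_0^t\Big(\frac{T-s}8|m|^2-CR|\xi|^2-CR^2\Big)ds .$$
Along the sequence given by Proposition \ref{drift}, $\E_\nu\Psi_t\to\phi(b)\leq C$. Also
$$\Psi_0\geq-8|\nabla\phi(a)|^2-\tfrac T2\Delta\phi(a)\geq-Cd_0^2-CTR.$$
Since $\beta=m+\xi$ and $\|\xi\|^2\leq4\EE(F)$, this proves (\ref{virial}).

Step (d). Let $\rho_1=\sup_{t\leq T/2}r(\omega_t)$, and suppose that $F$ vanishes outside $\{\rho\leq R,\ \rho_1\geq R/16\}$. By (\ref{size}) with $t=T/2$ and the Cauchy--Schwarz inequality,
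$$\frac R{16}\leq Cd_0+\Big(\E_\nu\int_0^T\tau|\beta|^2dt\Big)^{1/2}.$$
With (\ref{virial}) we get $R^2\leq C(R\,\EE(F)+TR^2+d_0^2)$. Choose $T_0$ so that $CT_0\leq\frac14$. Then
\begin{equation}\label{half}
\EE(F)\geq cR\,\E F^2\qquad\text{for }T\leq T_0\text{ and }R\geq Cd_0 .
\end{equation}

Finally let $F$ be as in (\ref{shell}), and put $\vartheta=\frac\pi2\chi(4\rho_1/R)$. The function $F\cos\vartheta$ lives on $\{\rho_1\geq R/8\}$, so (\ref{half}) applies to it. The function $F\sin\vartheta$ lives on paths with $\sup_{t\geq T/2}r(\omega_t)\geq R/4$. After time reversal distances are measured from $a$, and for $R\geq8d_0$ it satisfies the hypothesis of (\ref{half}) with $2R$ in place of $R$. By (\ref{ims}) the splitting costs at most $CR^{-2}\E F^2$. This proves (\ref{shell}), with $c$ and $R_0$ independent of $T\leq T_0$.
\end{proof}

\begin{lem}\label{phase}
Take $\psi=\frac12\log\theta$ if the sectional curvature is bounded above by a negative constant, and $\psi=0$ if $M$ is symmetric. Then $\nabla\psi$, $\Hess\psi$ and $\tau\nabla W$ are bounded on $[0,T)\times M$.
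\end{lem}

\begin{proof}
Step (a). Suppose the curvature is at most $-\kappa^2<0$. By (\ref{W}) it suffices to bound $\nabla^j\psi$, $j\geq1$, on $\{r\geq1\}$. There, put $e=\nabla r$ and $A=\Hess r$. Then $Ae=0$, and $\kappa\leq A\leq C$ on $e^\perp$. For a $j$-tensor $\mathsf T$ let $A_i\mathsf T$ be the result of applying $A$ in the $i$th slot. We claim that $\mathsf T$ is bounded as soon as
\begin{equation}\label{tensor}
\nabla_e\mathsf T+\sum_{i=1}^jA_i\mathsf T\quad\text{and}\quad\mathsf T(\cdot,\dots,\cdot,e)\quad\text{are bounded.}
\end{equation}
Indeed, each $A_i$ is a nonnegative operator and $\<A_j\mathsf T,\mathsf T\>\geq\kappa(|\mathsf T|^2-C)$. So $\frac12\partial_r|\mathsf T|^2\leq-\kappa|\mathsf T|^2+C|\mathsf T|+C$ along rays from $b$, and the initial sphere $\{r=1\}$ is compact.

Let $j\geq3$, and suppose that $\nabla^ir$ is bounded for $1\leq i<j$. Differentiate $|\nabla r|^2=1$ first $j$ times and then, separately, $j-1$ times. Commuting derivatives produces only products of derivatives of the curvature with $\nabla^ir$, $1\leq i<j$. The two identities thus give (\ref{tensor}) for $\mathsf T=\nabla^jr$. By induction all $\nabla^jr$, $j\geq1$, are bounded.

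Hence the right side of $\<\nabla\psi,e\>=\frac12(\Delta r-(n-1)/r)$ is bounded together with all its derivatives. Differentiating this identity $j$ and $j-1$ times gives (\ref{tensor}) for $\mathsf T=\nabla^j\psi$, by induction on $j\geq1$.

Step (b). Suppose $M$ is symmetric. Its curvature operator is nonpositive, so the Jacobi operator of $v\in T_bM$ has the form $C_v^*C_v$, where the matrix $C_v$ is linear in $v$. The Jacobi operator is parallel along geodesics. Hence $\Delta f(\exp_bv)=\sum_is_i\coth s_i$, where $s_1,\dots,s_n$ are the singular values of $C_v$. This is a Lipschitz function of $v$, and $\exp_b^{-1}$ is $1$-Lipschitz. So $\tau\nabla W=\frac12\nabla\Delta f$ is bounded.
\end{proof}

\begin{lem}\label{smooth}
For each $R\geq1$ there is a smooth function $\phi$ with $0\leq\phi\leq C(1+r)^2$ and $|\nabla\phi|\leq C(1+r)$ such that, on $B_R$,
$$\Hess\phi\geq\tfrac12I,\qquad|\nabla^{2+j}\phi|\leq CR^{1+j/2},\quad j=0,1,2 .$$
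The constant $C$ is geometric.
\end{lem}

\begin{proof}
We use the smoothing of Greene and Wu \cite{GW} at the scale $\epsilon=\epsilon_0R^{-1/2}$, where $\epsilon_0\leq1$:
$$\phi(x)=\int_{T_xM}f(\exp_x\epsilon v)\,\varsigma(v)\,dv .$$
Here $\varsigma$ is a smooth radial probability density supported in the unit ball. The bounds on $\phi$ and $\nabla\phi$ are immediate.

Fix $x_0\in B_R$ and use normal coordinates on a ball of fixed radius about $x_0$. By bounded geometry, the metric, the map $(x,v)\mapsto\exp_xv$ and its inverse have geometric bounds on each derivative. By Lemma \ref{comp}, $f=f_1+f_2$, where $f_1$ is affine in these coordinates and
$$|df_1|\leq R,\qquad|f_2(x)|\leq CR|x|^2,\qquad|df_2(x)|\leq CR|x|.$$
The contribution of $f_1$ to $\phi$ has derivatives of orders $1$ to $4$ bounded by $CR$. The contribution of $f_2$ is its integral against a kernel supported in $d(x,x')\leq\epsilon$, whose $i$th derivatives in $x$ are $O(\epsilon^{-n-i})$. So its $i$th derivatives at $x_0$ are $O(R\epsilon^{2-i})$. This gives the upper bounds once $\epsilon_0$ is fixed.

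For the lower bound let $x(s)$ be a unit speed geodesic with $x(0)=x_0$. Let $v(s)$ be parallel along it with $v(0)=v$, and put $c_v(s)=\exp_{x(s)}v(s)$. At $s=0$ we have $|\dot c_v|^2=1+O(|v|)$. The covariant acceleration of $c_v$ is smooth in $v$ and vanishes for $v=0$, so in coordinates it is $Lv+O(|v|^2)$ with $L$ linear and bounded. As $\Hess f\geq I$,
$$\frac{d^2}{ds^2}f(c_v(s))\Big|_{s=0}\geq1-C|v|+df_1(Lv)-CR|v|^2 .$$
The third term is odd in $v$ and averages to zero. Hence $\Hess\phi\geq1-C\epsilon_0-C\epsilon_0^2$, which is at least $\frac12$ for a small geometric $\epsilon_0$.
\end{proof}

\section{An estimate over loops trapped near a circle}

We now construct the example. On $\R^2\times\R$, with coordinates $(x,y)$ and origin $o$, consider the metric
\begin{equation}\label{metric}
A\,|dx|^2+dy^2,\qquad A=1+k(x)y^2 .
\end{equation}

\begin{lem}\label{curv}
Suppose that $1\leq k\leq2$, $|\nabla k|\leq\frac12$, $|\Delta k|\leq1$, and that all derivatives of $k$ are bounded. Then (\ref{metric}) is a Cartan--Hadamard metric of bounded geometry.
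\end{lem}

\begin{proof}
The metric dominates the Euclidean one, so it is complete. Put $\varphi=\frac12\log A$, $e_i=e^{-\varphi}\partial_{x_i}$ and $e_3=\partial_y$. The connection coefficients in this orthonormal frame are $\pm e_i\varphi$ and $0$. They are bounded together with all their derivatives along the frame, which gives bounded geometry.

By the structure equations, in the basis $e_1\wedge e_2,\ e_1\wedge e_3,\ e_2\wedge e_3$ the negative of the curvature operator is
$$\begin{pmatrix}P&c^{\mathsf T}\\c&QI_2\end{pmatrix},\qquad Q=\varphi_{yy}+\varphi_y^2=\frac k{A^2},\qquad|c|=e^{-\varphi}|\nabla_x\varphi_y|=\frac{|y||\nabla k|}{A^{5/2}},$$
where
$$P=e^{-2\varphi}\Delta_x\varphi+\varphi_y^2=\frac{y^2}{A^2}\Big(k^2+\frac12\Delta k-\frac{y^2|\nabla k|^2}{2A}\Big)\geq\frac{3y^2}{8A^2}.$$
Since $|c|^2/Q\leq y^2/(4A^2)\leq P$, the matrix is nonnegative.
\end{proof}

Choose a smooth $V_0:\R\to[0,2]$ with $V_0(z)=z^2$ for $|z|\leq1$ and $V_0(z)=2$ for $|z|\geq2$. Choose radii with $\varrho_1\geq10$ and $\varrho_{j+1}^{1/3}\geq10\varrho_j$. Let $z_j(x)=|x-(\varrho_j,0)|-\varrho_j$ be the signed distance to a circle of radius $\varrho_j$ through the origin, and put
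$$V=2+\sum_j\big(V_0(z_j)-2\big)\big(1-\chi(\varrho_j^{-1/3}|x|)\big),\qquad U=1+\vv^2V,\qquad k=U^2 .$$
The terms of the sum have disjoint supports and uniformly bounded derivatives. Fix $\vv\in(0,\frac14]$ so small that Lemma \ref{curv} applies, and call the resulting manifold $M$. We have $1\leq U\leq\frac98$, and
\begin{equation}\label{groove}
U=1+\vv^2z_j^2\qquad\text{where }|z_j|\leq1\text{ and }|x|\geq\varrho_j^{1/3}.
\end{equation}

Let $T$ be so large that $\delta:=2\pi/(\vv^2T)\leq\frac14$, and let $\p=\p_{o,o}^T$. For the rest of the section $j$ is sufficiently large, depending on $T$. The constants $C,c$ and those in $O(\cdot)$ may depend on $T$ but not on $j$. \emph{The constants $C_0,c_0>0$ depend on neither.}

Write $\varrho=\varrho_j$ and $z=z_j$. Let $s$ be $\varrho$ times the polar angle about the centre of the circle, with $s=0$ at the origin. Put
$$v=\frac{2\pi\varrho}T,\qquad t_1=\frac\delta{\sqrt v},\qquad t_2=T-t_1,$$
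$$S=s-vt,\qquad Z=v^{1/4}(z+\delta),\qquad Y=v^{1/2}y,$$
where the determination of $s$ nearest to $vt$ is used. For $t\in[t_1,t_2]$ and $X\in M$ define
$$\Pi(t,X)=1\wedge\max\big(v^{-1/3}|S|,\ v^{-1/4}|Z|,\ v^{-1/4}|Y|\big),\qquad\Pi^*=\sup_{t_1\leq t\leq t_2}\Pi(t,\omega_t).$$
We call $\{\Pi\leq\frac12\}$ the \emph{tube}. In the tube $|z|\leq\frac34$ and $Y^2,Z^2\leq\sqrt v/4$. Also $|x|\geq c\sqrt v$ there, so (\ref{groove}) holds. Consider the events
$$G=\{\Pi^*\leq\tfrac14\},\qquad H=\{\tfrac14\leq\Pi^*<\tfrac12\}.$$

\begin{prp}\label{trap}
For $j$ large, $\p(G)>0$ and $\p(H)\leq e^{(C_0\delta-c_0)\sqrt v}\,\p(G)$.
\end{prp}

We first remove the large terms by a change of measure. In the tube,
$$\Delta=\frac1A\Big(\frac{\varrho^2}{(\varrho+z)^2}\partial_s^2+\partial_z^2+\frac1{\varrho+z}\partial_z\Big)+\partial_y^2+\frac{2ky}A\partial_y .$$
Define
$$\Gamma=\tfrac12UY^2+\tfrac12\vv Z^2,\qquad E_*=\tfrac12\big(v^2-v+\vv^2\delta^2v-\vv\sqrt v\big),\qquad\Theta=vs-E_*t-\Gamma,$$
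and $\RR=e^{-\Theta}(\partial_t+\frac12\Delta)e^\Theta$. Using $v/\varrho=\vv^2\delta$ and $A^{-1}=1-U^2y^2+O(y^4)$, we find that the derivatives in $s$, $y$ and $z$ contribute to $\RR$, respectively,
\begin{align*}
&\tfrac12v^2-\vv^2\delta vz-\tfrac12vU^2Y^2+O(1+Y^4),\\
&\tfrac12vU^2Y^2-\tfrac12v-\tfrac12\vv^2vz^2+O(Y^2),\\
&\tfrac12\vv^2v(z+\delta)^2-\tfrac12\vv\sqrt v+O\big(1+Y^4+v^{1/4}|Z|Y^2\big).
\end{align*}
The explicit terms add up to $E_*$. Therefore
\begin{equation}\label{res}
|\RR|\leq Cv^{1/4}(1+Z^2+Y^4)\qquad\text{in the tube.}
\end{equation}

In the tube the diffusion with generator $\LL=\frac12\Delta+\nabla\Theta\cdot\nabla$ solves
\begin{align*}
dS&=\frac{\varrho}{(\varrho+z)\sqrt A}\,dB^1+v\Big(\frac{\varrho^2}{A(\varrho+z)^2}-1\Big)dt,\\
dZ&=\frac{v^{1/4}}{\sqrt A}\,dB^2+\frac1A\Big(-\vv\sqrt v\,Z-\vv^2v^{1/4}zY^2+\frac{v^{1/4}}{2(\varrho+z)}\Big)dt,\\
dY&=\sqrt v\,dB^3-(vU-k/A)Y\,dt ,
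\end{align*}
with independent Brownian motions $B^i$. We use these equations for all real $S$, with $U=1+\vv^2z^2$. We run them up to the first time $\sigma$ at which $|Z|$ or $|Y|$ reaches $v^{1/4}/2$. Let $\Q_X$ denote the law, and the expectation, for the solution started at time $t_1$ from a point $X$ of the tube. Note that $(Z,Y)$ is independent of $B^1$, and that the drift of $S$ is $O(1+Y^2)$.

\begin{lem}\label{tilt}
For $j$ large the following hold uniformly in $X$.
\begin{enumerate}
\item[(a)] For each fixed $K\geq1$, $\Q_X\exp\big(Kv^{1/4}\int_{t_1}^{\sigma\wedge t_2}(Z^2+Y^4)dt\big)\leq e^{C_Kv^{1/4}}$.
\item[(b)] $\Q_X[\exp(\frac78Y_{t_2}^2);\ \sigma>t_2]\leq C$.
\item[(c)] If $\Pi(t_1,X)\leq\frac18$, then $\Pi$ reaches $\frac14$ by time $t_2$ with probability at most $e^{-c_0\sqrt v}$.
\item[(d)] Suppose $|S|\leq\delta$ and $|Z|,|Y|\leq1$ at $(t_1,X)$. Then with probability at least $c$ the event $G$ occurs, $\int_{t_1}^{t_2}|\RR|dt\leq Cv^{1/4}$, and at time $t_2$ we have $|S|\leq\delta$ and $|Z|,|Y|\leq C$.
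\end{enumerate}
\end{lem}

\begin{proof}
All the estimates below are made before time $\sigma$, when $A=1+o(1)$ as $j\to\infty$.

(a) The equations give
$$\LL Z^2\leq-\vv\sqrt vZ^2+C(\sqrt v+Y^4),\qquad\LL Y^4\leq-2vY^4+9v.$$
So $J=\vv^{-1}v^{-1/4}Z^2+v^{-3/4}Y^4$ satisfies
\begin{equation}\label{J}
\LL J\leq-v^{1/4}(Z^2+Y^4)+Cv^{1/4},\quad|\nabla J|^2\leq C(Z^2+Y^4),\quad0\leq J\leq Cv^{1/4}.
\end{equation}
For large $j$ it follows that $\exp\big(2KJ+Kv^{1/4}\int(Z^2+Y^4)-C_Kv^{1/4}t\big)$ is a supermartingale. This proves (a).

(b) We have
\begin{equation}\label{Y}
\LL e^{7Y^2/8}\leq\tfrac78v\big(1-\tfrac15Y^2\big)e^{7Y^2/8}\leq-ve^{7Y^2/8}+Cv .
\end{equation}
So the expectation in (b) is at most $e^{-v(t_2-t_1)}e^{\sqrt v}+C$.

(c) If $|Z|\geq v^{1/4}/8$, then $|z|\leq3v^{-1/4}|Z|$. Since $Y^2\leq\sqrt v/4$ and $\vv\leq\frac14$, the product of $Z$ and its drift is then at most $-\frac12\vv\sqrt vZ^2$. Hence $\LL e^{\vv Z^2/4}\leq0$ in this region, while $\LL e^{\vv Z^2/4}\leq Cve^{\vv\sqrt v/256}$ elsewhere. By optional stopping, $|Z|$ reaches $v^{1/4}/4$ before $\sigma\wedge t_2$ with probability at most $Cve^{-3\vv\sqrt v/256}$. The same argument with (\ref{Y}) treats $Y$.

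By (a), the integral of the absolute value of the drift of $S$ exceeds $v^{1/3}/16$ with probability at most $e^{-cv^{7/12}}$. The martingale part of $S$ has quadratic variation at most $2T$. So its absolute value reaches $v^{1/3}/16$ with probability at most $2e^{-cv^{2/3}}$. This proves (c).

(d) By (\ref{J}), $\LL J\leq-\vv\sqrt vJ+Cv^{1/4}$, and initially $J\leq Cv^{-1/4}$. Hence $\Q_X[Z_{t_2}^2;\sigma>t_2]\leq C$. Together with (a), (b) and (c), this gives an event of probability at least $\frac12$, determined by $(Z,Y)$, on which
$$\sigma>t_2,\qquad|Z_{t_2}|,|Y_{t_2}|\leq C,\qquad\int_{t_1}^{t_2}(Z^2+Y^4)dt\leq C .$$
Given $(Z,Y)$ in this event, $S_{t_2}$ is Gaussian, with mean $O(1)$ and variance between $T/4$ and $2T$. So $|S_{t_2}|\leq\delta$ with conditional probability at least $c$. Remove the event in (c), and use (\ref{res}).
\end{proof}

\begin{proof}[Proof of Proposition \ref{trap}]
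Step (a). Let $\mathcal A$ be $G$ or $H$. By the Markov property and Girsanov's theorem,
\begin{equation}\label{gir}
p_T(o,o)\,\p(\mathcal A)=\int\mathsf a(X)\,\Q_X\Big[1_{\mathcal A}\,e^{\int_{t_1}^{t_2}\RR dt}\,\mathsf b(\omega_{t_2})\Big]dX .
\end{equation}
The integral is over the section of the tube at time $t_1$, and
$$\mathsf a(X)=p_{t_1}(o,X)e^{\Theta(t_1,X)},\qquad\mathsf b(X)=p_{t_1}(o,X)e^{-\Theta(t_2,X)}.$$

Let $X=(x,y)$ lie in the section at time $t_1$ or $t_2$. Its arc distance from the origin is $s'=vt_1\pm S$, with the upper sign at $t_1$. Then
$$|x|^2=z^2+4\varrho(\varrho+z)\sin^2\frac{s'}{2\varrho},\qquad\text{so}\qquad\frac{\big||x|^2-z^2-s'^2\big|}{t_1}\leq\frac{C_0s'^2}{\varrho\,t_1}\leq C_0\delta\sqrt v .$$
Also $|x|\leq d(o,X)\leq|x|+2y^2$. For the upper bound, travel in the plane $y=0$ for a distance $|x|-1$, and then along a coordinate segment to $X$. As $|x|\leq3vt_1=3\delta\sqrt v$, Lemma \ref{comp} gives
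$$\log p_{t_1}(o,X)=-\tfrac12v^2t_1\mp vS-\frac{S^2+z^2}{2t_1}+\mathrm{err},$$
where $\mathrm{err}$ stands for any quantity between $-C_0\delta\sqrt v-8Y^2$ and $C_0\delta\sqrt v$.

Now $\Theta=vS+(v^2-E_*)t-\Gamma$ and $|E_*-\frac12v^2|\leq v$. With $\mathsf k=e^{-(v^2-E_*)T}$ we obtain
\begin{equation}\label{ab}
\log\mathsf a=-\frac{S^2+z^2}{2t_1}-\Gamma+\mathrm{err},\qquad\log\frac{\mathsf b}{\mathsf k}=-\frac{S^2+z^2}{2t_1}+\Gamma+\mathrm{err}.
\end{equation}

Step (b). If $|S|\leq\delta$ and $|Z|,|Y|\leq C$, then $(S^2+z^2)/2t_1\leq2\delta\sqrt v$. So both expressions in (\ref{ab}) are at least $-C_0\delta\sqrt v$. The starting points allowed in Lemma \ref{tilt}(d) form a set of volume at least $cv^{-3/4}$. Hence (\ref{gir}) gives
$$p_T(o,o)\,\p(G)\geq\mathsf k\,e^{-C_0\delta\sqrt v}.$$

Step (c). Since $z^2\geq\frac12(z+\delta)^2-\delta^2$, we have $z^2/2t_1\geq Z^2/4\delta-\frac12\delta\sqrt v$. As $1/4\delta\geq\vv/2$ and $U\leq\frac98$, (\ref{ab}) gives
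$$\mathsf b\leq\mathsf k\exp\big(C_0\delta\sqrt v+\tfrac9{16}Y^2\big).$$
Apply H\"older's inequality with exponents $6,6,\frac32$, and use (\ref{res}) and Lemma \ref{tilt}(a),(b). We get
$$\Q_X\Big[1_He^{\int\RR dt}\,\mathsf b(\omega_{t_2})\Big]\leq\mathsf k\,e^{C_0\delta\sqrt v}\,\Q_X(H)^{1/6}.$$
If $\Pi(t_1,X)\leq\frac18$, then $\Q_X(H)\leq e^{-c_0\sqrt v}$ by Lemma \ref{tilt}(c), and $\mathsf a(X)\leq e^{C_0\delta\sqrt v}$. Otherwise $S^2/2t_1+\Gamma\geq\vv\sqrt v/128$, so that $\mathsf a(X)\leq e^{(C_0\delta-c_0)\sqrt v}$. The section has volume at most $v$. Hence
$$p_T(o,o)\,\p(H)\leq\mathsf k\,e^{(C_0\delta-c_0)\sqrt v}.$$
Dividing by the bound of Step (b) completes the proof.
\end{proof}

\section{The Main Theorem}

\begin{thm}\label{main}
Let $M$ be a Cartan--Hadamard manifold of bounded geometry.
\begin{enumerate}
\item[(i)] There is a geometric constant $T_0>0$ such that $\lambda(a,b,T)>0$ for all $a,b\in M$ and $T\leq T_0$. Moreover $\lambda(a,b,T)\to1$ as $T\to0$.
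\item[(ii)] If the sectional curvature is bounded above by a negative constant, or if $M$ is a symmetric space, then $\lambda(a,b,T)>0$ for all $a,b\in M$ and all $T>0$.
\item[(iii)] For the three dimensional manifold of Section 5 there is $T_1<\infty$ such that $\lambda(o,o,T)=0$ for every $T\geq T_1$.
\end{enumerate}
\end{thm}

\begin{proof}
Step (a). The positivity of $\lambda$ in (i) and (ii) follows from Propositions \ref{crit} and \ref{far}.

Step (b). For the limit in (i), let $C_1$ be the constant in (\ref{lyap}) for $T\leq T_0$. By truncation, (\ref{lyap}) holds for all $F\in\DD$. Fix $l>\max(d(a,b),4C_1)$ and put $\vartheta=\frac\pi2\chi(\rho/l)$.

The function $F\cos\vartheta$ vanishes on $\{\rho\leq l/2\}$, so (\ref{lyap}) gives $\EE(F\cos\vartheta)\geq\E(F\cos\vartheta)^2$. The function $F\sin\vartheta$ vanishes on $\{\rho\geq l\}$, and it is orthogonal to a given $G\in L^2(\p)$ whenever $F$ is orthogonal to $G\sin\vartheta$. By (\ref{ims}) and the definition of $\lambda^l$,
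$$\min(\lambda^l(T),1)-CT\leq\lambda^\infty(T)\leq\lambda^l(T).$$
Lemma \ref{aida} now gives $\lambda(a,b,T)\to1$.

Step (c). For (iii), choose $T_1$ so that $\delta\leq\frac14$ and $C_0\delta\leq c_0/2$ for $T\geq T_1$, with the constants of Proposition \ref{trap}. Fix such a $T$ and let $F_j=\chi(2\Pi^*)$. This function equals $1$ on $G$, and its gradient vanishes off $H$. The Lipschitz constant of $\Pi(t,\cdot)$ is at most $Cv^{1/4}$, so
$$\EE(F_j)\leq C\sqrt v\,\p(H).$$
A loop with $F_j\neq0$ reaches distance $\varrho_j$ from $o$. Hence $\p(F_j\neq0)\to0$, and for large $j$,
$$\Var(F_j)\geq\big(1-\p(F_j\neq0)\big)\E F_j^2\geq\tfrac12\p(G).$$
By Proposition \ref{trap}, $\EE(F_j)/\Var(F_j)\leq C\sqrt v\,e^{-c_0\sqrt v/2}$. This tends to zero as $j\to\infty$.
\end{proof}

\begin{cor}\label{closed}
Let $M'$ be a closed manifold of nonpositive sectional curvature. There is $T_0>0$ such that, for $T\leq T_0$, the Poincar\'e inequality holds on every connected component of every pinned path space over $M'$, for the pinned Wiener measure conditioned on that component. If $M'$ has negative curvature or is locally symmetric, this is true for all $T>0$.
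\end{cor}

\begin{proof}
The universal cover $M$ is a Cartan--Hadamard manifold of bounded geometry. Lifting paths identifies a component with $\Omega_{a,b}$ for some $a,b\in M$, and the conditioned measure with $\p_{a,b}^T$. A cylinder function lifts to a cylinder function with the same gradient. So Theorem \ref{main} applies.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Ai1} S. Aida, Uniform positivity improving property, Sobolev inequalities, and spectral gaps, J. Funct. Anal. 158 (1998), 152--185.
\bibitem{Ai2} S. Aida, Logarithmic derivatives of heat kernels and logarithmic Sobolev inequalities with unbounded diffusion coefficients on loop spaces, J. Funct. Anal. 174 (2000), 430--477.
\bibitem{Ai3} S. Aida, Asymptotics of spectral gaps on loop spaces over a class of Riemannian manifolds, J. Funct. Anal. 269 (2015); arXiv:1401.6739.
\bibitem{CHL} M. Capitaine, E. P. Hsu and M. Ledoux, Martingale representation and a simple proof of logarithmic Sobolev inequalities on path spaces, Electron. Comm. Probab. 2 (1997), 71--81.
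\bibitem{CY} J. Cheeger and S.-T. Yau, A lower bound for the heat kernel, Comm. Pure Appl. Math. 34 (1981), 465--480.
\bibitem{CLW1} X. Chen, X.-M. Li and B. Wu, A Poincar\'e inequality on loop spaces, J. Funct. Anal. 259 (2010), 1421--1442.
\bibitem{CLW2} X. Chen, X.-M. Li and B. Wu, A concrete estimate for the weak Poincar\'e inequality on loop space, Probab. Theory Related Fields 151 (2011), 559--590.
\bibitem{DM} E. B. Davies and N. Mandouvalos, Heat kernel bounds on hyperbolic space and Kleinian groups, Proc. London Math. Soc. 57 (1988), 182--208.
\bibitem{DGM} A. Debiard, B. Gaveau and E. Mazet, Th\'eor\`emes de comparaison en g\'eom\'etrie riemannienne, Publ. Res. Inst. Math. Sci. 12 (1976), 391--425.
\bibitem{Dr} B. K. Driver, A Cameron--Martin type quasi-invariance theorem for Brownian motion on a compact Riemannian manifold, J. Funct. Anal. 110 (1992), 272--376.
\bibitem{Eb1} A. Eberle, Absence of spectral gaps on a class of loop spaces, J. Math. Pures Appl. 81 (2002), 915--955.
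\bibitem{Eb2} A. Eberle, Local spectral gaps on loop spaces, J. Math. Pures Appl. 82 (2003), 313--365.
\bibitem{ET} K. D. Elworthy and A. Truman, Classical mechanics, the diffusion (heat) equation and the Schr\"odinger equation on a Riemannian manifold, J. Math. Phys. 22 (1981), 2144--2166.
\bibitem{Fa} S. Fang, In\'egalit\'e du type de Poincar\'e sur l'espace des chemins riemanniens, C. R. Acad. Sci. Paris S\'er. I 318 (1994), 257--260.
\bibitem{Fo} H. F\"ollmer, Time reversal on Wiener space, Lecture Notes in Math. 1158, Springer, 1986, 119--129.
\bibitem{GW} R. E. Greene and H. Wu, $C^\infty$ approximations of convex, subharmonic, and plurisubharmonic functions, Ann. Sci. \'Ecole Norm. Sup. 12 (1979), 47--84.
\bibitem{Gr} L. Gross, Logarithmic Sobolev inequalities on loop groups, J. Funct. Anal. 102 (1991), 268--313.
\bibitem{Hs} E. P. Hsu, Logarithmic Sobolev inequalities on path spaces over Riemannian manifolds, Comm. Math. Phys. 189 (1997), 9--16.
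\bibitem{LC} R. Lassalle and A. B. Cruzeiro, An intrinsic calculus of variations for functionals of laws of semi-martingales, Stochastic Process. Appl. 129 (2019).
\bibitem{Le} J. Lehec, Representation formula for the entropy and functional inequalities, Ann. Inst. Henri Poincar\'e Probab. Stat. 49 (2013), 885--899.
\bibitem{Si} B. Simon, Some quantum operators with discrete spectrum but classically continuous spectrum, Ann. Physics 146 (1983), 209--220.
\bibitem{Wa} F.-Y. Wang, Criteria of spectral gap for Markov operators, J. Funct. Anal. 266 (2014), 2137--2152.
\end{thebibliography}

\end{document}
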